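# Loops in lattice animals and the percolation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bond animals in $\mathbb Z^d$, $d\ge2$, with $n$ edges and surface-area-to-volume ratio $\beta$, and prove that their geometry changes at $\beta=1/p_c-1$. Above this value, loops vanish on large scales: every scaling limit is a tree, and distance, resistance and the number of cut vertices between two typical points agree up to a factor $n^{o(1)}$. The same holds for uniformly chosen animals, and for every subcritical percolation cluster conditioned on its size.

Below $1/p_c-1$, the animal contains a 2-connected subgraph of nearly linear size. In this regime we also prove, in every dimension, Hammond's conjecture that the correction to the exponential growth of the number of animals is given by the Wulff constant.

## 1 Introduction

A uniformly chosen lattice animal with $n$ edges has of order $n$ independent cycles. Since the work of Lubensky and Isaacson [17], physicists have nonetheless regarded it as a branched polymer, whose cycles are invisible on large scales in every dimension. The same is expected of a subcritical percolation cluster conditioned to be large. A large finite supercritical cluster, by contrast, is a compact droplet.

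Hammond [11] placed these objects in one family. If an animal $A$ contains the origin and has $n$ edges and $m$ outlying edges, then the open cluster $\mathcal C$ of the origin satisfies
$$\mathbb P_p(\mathcal C=A)=p^n(1-p)^m .$$
It is thus natural to sort animals by the ratio $\beta=m/n$. Their number grows at an exponential rate $f(\beta)$, which equals $(1+\beta)^{1+\beta}/\beta^\beta$ precisely when $\beta\le\alpha:=1/p_c-1$ [6, 11].

One aim of [11] was to show that $\theta(p_c)=0$, which has recently been proved by other means (see [16, 3]). That paper also describes, without proof, a collapse from stringy to compact animals as $\beta$ falls through $\alpha$, and it conjectures the correction to the exponential growth below $\alpha$. Here we establish the collapse and the conjecture.

Section 2 gives definitions and states the theorems. In Section 3 we show that, above $\alpha$, two complementary connected parts of a typical animal touch in only $O(\log^2 n)$ places. The proof rewrites the weights as those of a percolation model and applies the BK inequality.

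Section 4 deduces that large loops are absent. A long loop contains a thin strand, which can be cut in many places, while the cut can be repaired in only a few. Cut configurations therefore far outnumber uncut ones.

Section 5 treats $\beta<\alpha$. We show that a large finite cluster stays essentially unchanged when all but a few edges are resampled, and use this to prescribe its perimeter at negligible cost. A counting estimate needed in Section 3 is proved in the Appendix.

## 2 Notations and results

### 2.1 General definitions

We fix $d\ge2$ and put $\gamma=(d-1)/d$.

**Definition 2.1.** An *animal* $A$ is a finite connected subgraph of $\mathbb Z^d$, possibly a single vertex. It has vertex set $V(A)$, graph distance $\operatorname{dist}$, and $n(A)$ edges. A lattice edge *touches* a set if it has an endpoint there.

- An edge that touches $V(A)$ but is not in $A$ is *outlying*. There are $m(A)$ of these, and $T(A)=n(A)+m(A)$.
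- An outlying edge with both endpoints in $V(A)$ is a *contact*.
- A *block* is a maximal subgraph that is 2-connected or a single edge.

Let $\Gamma_{n,m}$ be the set of animals containing $0$ with $n$ edges and $m$ outlying edges. Put $\Gamma_n=\bigcup_m\Gamma_{n,m}$ and $\sigma_{n,m}=|\Gamma_{n,m}|$. Let $\sigma'_{n,m}$ count the same animals up to translation, so that $\sigma'_{n,m}\le\sigma_{n,m}\le(n+1)\sigma'_{n,m}$. Always $m\le2(d-1)n+2d$. Following [11], for $\beta\in(0,2(d-1))$ set
$$f(\beta)=\lim_n\sigma_{n,\lfloor\beta n\rfloor}^{1/n},\qquad a_n(\beta)=\sigma_{n,\lfloor\beta n\rfloor}/f(\beta)^n .$$

**Definition 2.2.** Let $\mu_{n,\beta}$ be the uniform law on $\Gamma_{n,\lfloor\beta n\rfloor}$. For $y>0$, let $\nu_{n,y}$ be the law on $\Gamma_n$ proportional to $y^{m(A)}$.

Thus $\nu_{n,1}$ is uniform, and $\nu_{n,1-p}$ is the law of $\mathcal C$ given $n(\mathcal C)=n$.

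The letters $C,c$ denote positive constants that do not depend on $n$ and may change between occurrences. "With high probability" means with probability tending to one as $n\to\infty$.

### 2.2 Statement of the theorems

**Theorem 2.1.** *Let $A$ have law $\mu_{n,\beta}$ with $\beta\in(\alpha,2(d-1))$, or law $\nu_{n,y}$ with $y>1-p_c$. Fix $j\ge2$, and let $x_1,\dots,x_j$ be independent uniform vertices of $A$. The following hold with high probability.*

1. *The number of vertices that separate $x_1$ from $x_2$ is at least $\operatorname{dist}(x_1,x_2)\,e^{-C(\log\log n)^2}$.*
2. *There are points $u_1,\dots,u_j$ in a metric tree such that the distance from $u_i$ to $u_l$ is within a factor $1\pm1/\log n$ of $\operatorname{dist}(x_i,x_l)$, for all $i,l$.*
3. *Every block of $A$ has at most $n^{1-c/\log\log n}$ vertices.*

**Remark.** Separating vertices supply disjoint cutsets of at most $2d$ edges. By part 1 and the Nash-Williams inequality, the effective resistance between $x_1$ and $x_2$ is therefore $\operatorname{dist}(x_1,x_2)\,n^{-o(1)}$.

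**Corollary 2.2.** *Let $A$ be as in Theorem 2.1, and let $(r_n)$ be any positive sequence. Every subsequential Gromov–Hausdorff limit in law of $(V(A),\operatorname{dist}/r_n)$ is almost surely a real tree. With the uniform measure on $V(A)$, the support of every subsequential Gromov–Prokhorov limit almost surely embeds isometrically in a real tree.*

**Theorem 2.3.** *Let $\beta\in(0,\alpha)$ and $p=1/(1+\beta)$.*

1. *There is $D(p)\in(0,\infty)$, given by (5.1), such that*
$$\lim_n\frac{-\log a_n(\beta)}{n^\gamma}=\lim_n\frac{-\log\mathbb P_p(n\le n(\mathcal C)<\infty)}{n^\gamma}=D(p).$$
2. *Under $\mu_{n,\beta}$ and under $\nu_{n,1-p}$, with high probability some block has at least $n/(\log n)^C$ vertices.*

For $d=3$, part 1 is the conjecture of [11, Section 4.4]. Part 2 shows that the thresholds in Theorem 2.1 cannot be lowered. Above $\alpha$ the correction is far smaller.

**Theorem 2.4.** *For $\beta\in(\alpha,2(d-1))$ and large $n$, we have $e^{-C\log^2n}\le a_n(\beta)\le Cn$.*

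**Remark.** We do not prove that scaling limits exist, or identify any exponent. The case $\beta=\alpha$ and site animals are not treated.

### 2.3 Some lemmas

The first lemma is the concatenation used in [11]. Put $\mathbf e=(2,2d-4)$.

**Lemma 2.5.** *For $\mathbf v,\mathbf v'\in\mathbb N^2$, we have $\sigma'_{\mathbf v+\mathbf v'+\mathbf e}\ge\sigma'_{\mathbf v}\sigma'_{\mathbf v'}$.*

**Proof.** Join the lexicographically greatest vertex of one animal to the least vertex of a translate of the other, by two edges in the first coordinate direction. This adds $2$ edges and $2d-4$ outlying edges, and the two animals can be recovered. $\Box$

Let $Z_n(y)=\sum_m\sigma_{n,m}y^m$. By Lemma 2.5 and Fekete's lemma, $\lambda(y)=\lim Z_n(y)^{1/n}$ exists, and
$$Z_n(y)\le C(n+1)\lambda(y)^n,\tag{2.1}$$
with $C$ locally uniform in $y$. The function $t\mapsto\log\lambda(e^t)$ is convex and Lipschitz.

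**Lemma 2.6.** *Let $J\subset(0,2(d-1))$ be compact. Then $\sigma'_{n,m}\ge1$ whenever $m/n\in J$ and $n$ is large.*

**Proof.** The vectors $\mathbf v+\mathbf e$ with $\sigma'_{\mathbf v}\ge1$ form a semigroup. It generates $\mathbb Z^2$: a vertex and an edge differ by $(1,2d-2)$, and the straight and U-shaped three-edge paths differ by $(0,1)$.

Straight paths give elements of slope $2(d-1)$, and large cubes give slopes near $0$. Choose two elements whose cone contains the slopes in $J$ in its interior. The semigroup meets every coset of the lattice they span, so it contains all integer points of a translate of this cone. $\Box$

The next bound is that of Aizenman, Delyon and Souillard [1].

**Lemma 2.7.** *Uniformly for $p$ in a compact subset of $(p_c,1)$, and for large $N$,*
$$\mathbb P_p\big(cN\le T(\mathcal C)\le N/2\big)\ge e^{-CN^\gamma}.$$

**Proof.** Take a cube with a corner at $0$ and about $N/(8d)$ vertices. Open the edges within its boundary and close those leaving it, at cost $e^{-CN^\gamma}$. The fraction of its vertices joined to the boundary is independent of these edges and has mean at least $\theta(p)$. It therefore exceeds $\theta(p)/2$ with probability at least $\theta(p)/2$. $\Box$

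Exponential decay in the subcritical phase [10, Theorem 6.75], Lemma 2.7 and the continuity of $\lambda$ give
$$\lim_n\mathbb P_p(n(\mathcal C)=n)^{1/n}=p\lambda(1-p)\ \begin{cases}<1,&p<p_c,\\=1,&p_c\le p<1.\end{cases}\tag{2.2}$$

### 2.4 Notes on earlier work

In high dimensions, the lace expansion gives mean-field behaviour for animals and trees [12], and a scaling limit for trees [7]. In general dimension, Soteros and Whittington [20] showed that animals with a fixed number of cycles have the same growth constant as trees. Typical animals have linearly many cycles, by Madras' pattern theorem [18], so they are not covered by that result.

Collapse transitions defined through the free energy are studied in [8], and numerically in [13]. Georgakopoulos and Panagiotis [9] extend the theory of $f$ to interfaces.

Several of our tools are borrowed. Splitting a tree into comparable parts was used by Janse van Rensburg [15] to bound the number of lattice trees below by $n^{-C\log n}\lambda^n$; Theorem 2.4 is an analogue at fixed perimeter. Such a splitting is combined with the BK inequality in [14]. The coarse graining of Section 5 is in the style of Pisztora [19].

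## 3 Contacts between two parts of an animal

**Definition 3.1.** A *split* of $A$ is a partition of $V(A)$ into two sets, each inducing a connected subgraph of $A$. Let $\kappa(A)$ be the largest number of lattice edges, in $A$ or not, that cross a split.

### 3.1 A change of weights

Fix $y>1-p_c$. The constants in this subsection are locally uniform in $y$. Set
$$z=1/\lambda(y),\qquad s=z+y,\qquad q=z/s,\qquad w(A)=z^{n(A)}y^{m(A)},$$
and extend $w$ additively to sets. By (2.1), $w(\Gamma_n)\le C(n+1)$. For animals containing $0$,
$$\mathbb P_q(\mathcal C=A)=s^{-T(A)}w(A).\tag{3.1}$$

The hypothesis on $y$ enters through the inequality $s>1$. This is clear if $y\ge1$, and otherwise it follows from (2.2) with $p=1-y$. By (3.1), $\mathbb P_q(n(\mathcal C)=n)$ then decays exponentially, so $q<p_c$ by (2.2). Hence $\mathcal C$ is finite, and
$$\mathbb P_q(T(\mathcal C)\ge N)\le CN^2s^{-N}\qquad(N\ge1).\tag{3.2}$$

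Let $E(v,i)$ be the event that at least $i$ edges touch the open cluster of $v$. It is increasing and depends on finitely many edges. We write $\circ$ for disjoint occurrence and use the BK inequality [10, Theorem 2.12].

**Lemma 3.1.** *For $n\ge2$ and $k\ge1$, we have $w\{A\in\Gamma_n:\kappa(A)\ge k\}\le n^Cs^{-k}$.*

**Proof.** Suppose that $\mathcal C\in\Gamma_n$, $T(\mathcal C)=N$ and $\kappa(\mathcal C)\ge k$. Take a split crossed by at least $k$ edges. Each crossing edge touches both sides. Thus $E(0,i)\circ E(v,N+k-i)$ occurs for some $i\le N$ and $v\in[-n,n]^d$.

By the BK inequality and (3.2), this has probability at most $n^Cs^{-N-k}$, since $k\le N\le Cn$. Multiply by $s^N$, use (3.1), and sum over $N$. $\Box$

**Lemma 3.2.** *For each large $N$, there is $(n,m)$ with $N\le n+m\le4N$ and $w(\Gamma_{n,m})\ge N^{-C}$.*

**Proof.** Let $Q_N=s^N\mathbb P_q(T(\mathcal C)\ge N)$. Since $w(\Gamma_n)=e^{o(n)}$, we have $\limsup Q_N^{1/N}\ge1$.

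Let $N\ge2$. If $T(\mathcal C)\ge N$, some open tree containing $0$ has at most $N$ vertices and is touched by at least $N$ edges. For each of $N$ such edges, hang a unit mass from an endpoint in the tree. At a centroid $v$, each branch carries mass at most $N/2$. The branches can therefore be put in two groups of masses $i$ and $N-i$, with $N/3\le i\le2N/3$. Then $E(v,i)\circ E(v,N-i)$ occurs. Consequently
$$Q_N\le N^{C_0}\max_{N/3\le i\le2N/3}Q_iQ_{N-i},$$
where $C_0$ depends only on $d$.

The sequence $R_N=(9N)^{C_0}Q_N$ thus satisfies $R_N\le\max_iR_iR_{N-i}$, over the same range of $i$. If $R_i\le1/2$ throughout $[N,3N]$, induction gives $R_i\le2^{-i/(3N)}$ for all $i\ge N$, a contradiction. So $Q_i\ge N^{-C}$ for some $i\in[N,3N]$.

By (3.2), the event $T(\mathcal C)>4N$ contributes at most $CN^2s^{-N}$ to $Q_i$. The lemma follows from (3.1). $\Box$

### 3.2 Typical animals

We treat the two laws in Theorem 2.1 together.

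- For $\nu_{n,y}$, put $\Omega_n=\Gamma_n$.
- For $\mu_{n,\beta}$, put $\Omega_n=\Gamma_{n,\lfloor\beta n\rfloor}$, and choose $y>1-p_c$ with $\lambda(y)=f(\beta)y^\beta$. The Appendix proves that such a $y$ exists, together with Theorem 2.4, using nothing beyond Section 3.1.

In both cases the law of $A$ is proportional to $w$ on $\Omega_n$, and
$$w(\Omega_n)\ge e^{-C\log^2n}.\tag{3.3}$$
In the second case this is Theorem 2.4. In the first, Lemma 3.2 supplies $n'\in[cn,n/2]$ with $w(\Gamma_{n'})\ge n^{-C}$. Lemma 2.5 then gives $w(\Gamma_n)\ge n^{-C}w(\Gamma_{n-n'-2})$, and we iterate $O(\log n)$ times.

We apply the pattern theorem [18, Theorem 2.1] to the pattern consisting of three sides of a unit square, with the fourth absent. It gives $\varepsilon_0>0$ such that, for large $n$, the animals in $\Gamma_n$ with fewer than $\varepsilon_0n$ contacts have total weight at most $e^{-\varepsilon_0n}$.

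Let $K=\lceil C_1\log^2n\rceil$, and define
$$\mathcal G=\{A\in\Omega_n:\ \kappa(A)\le K,\ A\text{ has at least }\varepsilon_0n\text{ contacts}\}.$$
For large $C_1$, Lemma 3.1 and (3.3) show that $A\in\mathcal G$ with high probability.

**Lemma 3.3.** *Let $\mathcal G^-$ be the set of animals obtained from members of $\mathcal G$ by deleting between $1$ and $2d$ edges and keeping all vertices. Then $w(\mathcal G^-)\le Cw(\Omega_n)$.*

**Proof.** If $i$ edges were deleted, adding any $i$ contacts yields a member of $\Omega_n$. There are at least $\binom{\lceil\varepsilon_0n\rceil}{i}$ choices. Each member of $\Omega_n$ arises at most $\binom ni$ times, and weights change by a bounded factor. $\Box$

## 4 The absence of large loops

### 4.1 Windows and strands

This subsection is deterministic. Fix an animal $A$ with $\kappa(A)\le K$, and two vertices $x,x'$. The *level* of $v$ is $h(v)=\operatorname{dist}(x,v)$.

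For $0\le a<h(x')$, let $Y_a$ be the component of $x'$ in the subgraph induced by $\{h>a\}$. Its complement consists of a ball about $x$ and components attached to that ball. So $Y_a$ and its complement form a split. Edges of $A$ leaving $Y_a$ go from level $a+1$ to level $a$.

**Definition 4.1.** A *window* is an integer interval $(a,b]$ with $0\le a<b<h(x')$. Its *strands* are the components of the subgraph induced by $Y_a\setminus Y_b$.

The *entries* of a strand are its vertices at level $a+1$. Its *exits* are its vertices with a neighbour in $Y_b$; these have level $b$. A *pinch* is a vertex that lies on every path in the strand from an entry to an exit.

For an integer $M\ge2$, a window is *loose* if it has at least two strands, one of which has at least $M$ pinches.

We record four observations.

- Every strand has an exit, because $Y_a$ is connected. A window therefore has at most $K$ strands.
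- A geodesic from an exit towards $x$ stays in the strand until it reaches an entry. It contains all the pinches, so these have distinct levels.
- If a window has only one strand, its pinches separate $x$ from $x'$.
- Each strand of a subwindow lies in a strand of the window. Each strand of the window contains at least one strand of the subwindow.

The next lemma says that a strand with few pinches must divide on a smaller scale.

**Lemma 4.1.** *Let $G$ be a strand of $(a,b]$ with fewer than $M$ pinches. In any partition of $(a,b]$ into subwindows, at most $M(K+1)$ subwindows have only one strand inside $G$.*

**Proof.** Add to $G$ a vertex $v_0$ of level $a$ joined to the entries, and a vertex $v_{l+1}$ of level $b+1$ joined to the exits. Let $v_1,\dots,v_l$ be the pinches, in order of level. Fewer than $M$ subwindows contain the level of a pinch. Every other subwindow $(a',b']$ satisfies
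$$h(v_i)\le a'<b'<h(v_{i+1})$$
for one of at most $M$ values of $i$.

Fix such an $i$. The vertices $v_i$ and $v_{i+1}$ are not adjacent. No single vertex separates them, since it would be a further pinch. By Menger's theorem they are joined by two paths with disjoint interiors $P$ and $P'$. These interiors lie in $G$, as otherwise one of $v_i,v_{i+1}$ would be a pinch that could be bypassed. Enlarge $P$ and $P'$, one adjacent vertex at a time, to the two sides of a split of $A$.

Consider a subwindow $(a',b']$ belonging to this $i$. Both paths start outside $Y_{a'}$ and end in $Y_{b'}$, where we regard $v_{l+1}$ as lying in $Y_b$. So both $P$ and $P'$ meet $Y_{a'}\setminus Y_{b'}$. If the subwindow has only one strand in $G$, that strand meets both sides of the split, and hence contains a crossing edge. Strands of different subwindows are disjoint, so at most $K$ subwindows behave in this way. $\Box$

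Set
$$k=\lfloor\log_2K\rfloor+1,\qquad R=2kKM(K+1),\qquad L=R^k.\tag{4.1}$$
Given $I_0=(a,a+L]$, let $I_{i+1}$ be chosen uniformly among the $R$ equal parts of $I_i$, for $0\le i<k$.

**Lemma 4.2.** *Suppose that $h(x')>a+L$, and that no vertex with level in $I_0$ separates $x$ from $x'$. Then, with probability at least $1/2$, one of $I_0,\dots,I_{k-1}$ is loose.*

**Proof.** If $I_i$ is not loose, all its strands have fewer than $M$ pinches. Indeed, a sole strand has no pinch, by the hypothesis. Lemma 4.1 then shows that $I_{i+1}$ has at least twice as many strands as $I_i$, except with conditional probability $KM(K+1)/R=1/(2k)$. Since $2^k>K$, the number of strands cannot double $k$ times. $\Box$

### 4.2 Cutting a strand

Now let $A$ be as in Theorem 2.1, and let $x,x'$ be independent uniform vertices.

**Lemma 4.3.** *Fix $0\le a<b$ and $M\ge2$.*

1. *The probability that $A\in\mathcal G$ and that $(a,b]$ is a loose window for $(x,x')$ is at most $CK/M$.*
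2. *Fix also $t>b$ and $N\ge1$. Consider the event that $A\in\mathcal G$, that at most $N$ components of $\{h>a\}$ reach level $t$, and that $(a,b]$ is loose for $(x,x'')$ for some $x''$ of level at least $t$. Its probability is at most $CNK/M$.*

**Proof.** For part 1, choose a strand $G$ with at least $M$ pinches, and let $v$ be one of the at least $M-1$ pinches of level less than $b$. Let $G^+$ be the set of vertices joined to an exit in $G-v$, and put $G^-=G\setminus G^+$. Then $G^+$ contains all exits and no entries. The set $G^-$ is connected and contains $v$ and all entries. Every edge of $A$ between $G^-$ and $G^+$ is incident to $v$.

Delete these edges, obtaining $A'$. The set $G^-$ is still attached to the complement of $Y_a$, and $G^+$ is still attached to $Y_b$. Another strand joins these two parts. So $A'$ is connected, and $A'\in\mathcal G^-$.

The ball of radius $a$ about $x$ is unchanged. The set $Y_a$ computed in $A'$ is
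$$Y_a'=Y_a\setminus G^- .$$
It defines a split of $A'$, which is also a split of $A$, and is therefore crossed by at most $K$ lattice edges. The deleted edges cross it, and $v$ is their common endpoint outside $Y'_a$.

Since $Y'_a$ is determined by $(A',x,x')$, at most $4^dK$ pairs $(A,v)$ give rise to a given triple. The vertex set has not changed, and $w(A)\le Cw(A')$. Summing over $A$ and averaging over $x,x'$, we find that the probability in question is at most
$$\frac{CK}{M-1}\cdot\frac{w(\mathcal G^-)}{w(\Omega_n)}.$$
Lemma 3.3 completes the proof of part 1.

For part 2, choose one suitable $x''$ for each $(A,x)$, and make the same deletion. It divides one component of $\{h>a\}$ into two. The other components, and their levels, are unchanged. So at most $N+1$ components reach level $t$ in $A'$. One of them is $Y'_a$, because deletion cannot reduce the level of $x''$. The number of preimages of $(A',x)$ is thus at most $(N+1)4^dK$, and we conclude as before. $\Box$

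Call $(a,a+L]$ *blank* if $h(x')>a+L$ and no vertex with level in this window separates $x$ from $x'$. The intervals $I_i$ are independent of $(A,x,x')$, so Lemmas 4.2 and 4.3 give our main estimate. For all $a\ge0$ and $M\ge2$, with $L$ as in (4.1),
$$\mathbb P\big(A\in\mathcal G,\ (a,a+L]\text{ is blank}\big)\le\frac{CkK}{M}.\tag{4.2}$$

### 4.3 Proof of Theorem 2.1

Take $M=\lceil(\log n)^7\rceil$. Then $L\le e^{C(\log\log n)^2}$, and the bound in (4.2) is at most $(\log n)^{-4}$ for large $n$.

Consider the windows $(iL,(i+1)L]$, $i\ge0$. By Markov's inequality, the probability that $A\in\mathcal G$ and at least $2^l/\log^2n$ of the first $2^l$ windows are blank is at most $(\log n)^{-2}$. With high probability, therefore, this happens for no $l\le\log_2n+1$.

Write $\ell=\operatorname{dist}(x,x')$. A ball of radius $r$ has at most $(2r+1)^d$ vertices, while $|V(A)|\ge n/d$. Hence
$$\mathbb P(\ell\le n^{1/(2d)})\le Cn^{-1/2}.\tag{4.3}$$
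So, with high probability, at most a fraction $2/\log^2n$ of the $\lceil\ell/L\rceil-1$ windows below level $\ell$ are blank. There are then at least $\ell/(3L)$ separating vertices, which proves part 1.

On the same event, a geodesic from $x$ to $x'$ spends at most $3\ell/\log^2n$ steps in any one block. With high probability this holds for all pairs among $x_1,\dots,x_j$.

For part 2, form the tree in which each block is joined to its vertices, and take the subtree spanned by $x_1,\dots,x_j$. Replace each block of degree two by an edge whose length is the distance in $A$ between its two neighbours. Contract each remaining block, together with its neighbours, to a point. There are at most $j-2$ of these. In the resulting metric tree, each distance has been reduced by a fraction at most $3j/\log^2n$. This proves part 2.

For part 3, take instead $M=\lceil n^{c/\log\log n}\rceil$, with $c$ so small that $L\le n^{1/(2d)}$. If $x,x'$ lie in a common block, then either $\ell\le L$ or $(0,L]$ is blank. Writing $B$ for a largest block, (4.2) and (4.3) give
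$$\mathbb E\big[(|V(B)|/|V(A)|)^2;\ A\in\mathcal G\big]\le Cn^{-1/2}+CkK/M .$$
Markov's inequality completes the proof. $\Box$

### 4.4 Proof of Corollary 2.2

A metric space embeds in a real tree if and only if it satisfies the four-point condition. The Gromov–Prokhorov assertion thus follows from Theorem 2.1(2) with $j=4$.

Suppose that Gromov–Hausdorff convergence holds along a subsequence, and fix $\delta>0$. By tightness, $r_n\ge cn^{1/d}$, and with high probability $A$ is covered by $N=\lceil\log n\rceil$ balls of radius $\delta r_n/2$. We work on this event, with $M=\lceil(\log n)^7\rceil$, so that $L=o(r_n)$.

Suppose that a block has diameter at least $8\delta r_n$. Let $u$ be its vertex nearest to $x$, and $x''$ its vertex farthest from $u$. Then $h(x'')\ge h(u)+4\delta r_n$, and no vertex at an intermediate level separates $x$ from $x''$. So there is a multiple $a$ of $\lceil\delta r_n\rceil$ such that $(a,a+L]$ is blank for $(x,x'')$, and
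$$h(x'')\ge t:=a+\lceil2\delta r_n\rceil .$$
The covering bounds the diameter of $A$, so only $O(N)$ values of $a$ are possible.

For $a'\in[a,a+L]$, vertices of level $t$ in different components of $\{h>a'\}$ are more than $\delta r_n$ apart. Hence at most $N$ components reach level $t$. By Lemmas 4.2 and 4.3(2), the probability that $A\in\mathcal G$, the covering exists and such a block is present is at most $CN^2kK/M$. This tends to zero.

Thus all blocks have diameter at most $8\delta r_n$ with high probability. The contraction in Section 4.3 then gives the four-point condition for all quadruples, up to an error $C\delta r_n$. Since $\delta$ is arbitrary and the limit is a geodesic space, it is a real tree. $\Box$

## 5 The collapsed phase: proof of Theorem 2.3

Fix $p=1/(1+\beta)>p_c$, and write $\theta=\theta(p)$. We use three known results.

- **(S1)** The limit $W(p)=\lim_k-k^{-\gamma}\log\mathbb P_p(k\le|V(\mathcal C)|<\infty)$ exists and lies in $(0,\infty)$. See [2] for $d=2$, [4] for $d=3$, and [5] in general.
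- **(S2)** For large $r$, the probability that the configuration in a box of side $5r$ has two distinct clusters of diameter at least $r$ is at most $e^{-cr}$. See [19] and [10, Section 7.4].
- **(S3)** For large $r$, the probability that $\mathcal C$ is finite and has radius at least $r$ is at most $e^{-cr}$ [10, Theorems 8.18 and 8.21].

Let $\rho=\frac12\mathbb E_p[\deg_{\mathcal C}(0);\ \mathcal C\text{ is infinite}]$ be the edge density of the infinite cluster, and set
$$D=D(p)=W(p)\,(\theta/\rho)^\gamma.\tag{5.1}$$
Since $f(\beta)=p^{-1}(1-p)^{-\beta}$, the quantity $a_n(\beta)$ equals $\mathbb P_p(\mathcal C\in\Gamma_{n,\lfloor\beta n\rfloor})$ up to a bounded factor.

When $\mathcal C$ is explored one edge at a time, the edges tested are exactly those touching it. Their states form an initial segment of an independent Bernoulli sequence. We use this fact twice below.

### 5.1 A crude bound

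Put $\Phi(n,m)=(n+m)^{n+m}/(n^nm^m)$. The usual quadratic bound on relative entropy gives, for $p'\in(0,1)$ and $N=n+m$,
$$\Phi(n,m)\,p'^n(1-p')^m\ge\exp\Big(-\frac{(n-p'N)^2}{Np'(1-p')}\Big).\tag{5.2}$$

**Lemma 5.1.** *If $m/n$ lies in a compact subset of $(0,\alpha)$ and $n$ is large, then $\sigma'_{n,m}\ge\Phi(n,m)e^{-Cn^\gamma}$.*

**Proof.** Start from $\mathbf v_0=(n,m)$. Given $\mathbf v_i=(n_i,m_i)$, let $N_i=n_i+m_i$ and $p_i=n_i/N_i$. Apply Lemma 2.7 at $p_i$, and Hoeffding's inequality to the exploration. They give $\mathbf u=(n',m')$ such that
$$cN_i\le n'+m'\le N_i/2,\qquad|n'-p_i(n'+m')|\le CN_i^{(1+\gamma)/2},$$
and
$$\sigma'_{\mathbf u}\,p_i^{n'}(1-p_i)^{m'}\ge e^{-CN_i^\gamma}.$$

Set $\mathbf v_{i+1}=\mathbf v_i-\mathbf u-\mathbf e$. Then $|p_{i+1}-p_i|\le CN_i^{(\gamma-1)/2}$. Lemma 2.5 and (5.2) yield
$$\frac{\sigma'_{\mathbf v_i}}{\Phi(\mathbf v_i)}\ge e^{-CN_i^\gamma}\,\frac{\sigma'_{\mathbf v_{i+1}}}{\Phi(\mathbf v_{i+1})}.$$

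The $N_i$ decrease geometrically. Stop when $N_i$ first falls below a large constant $N_*$. The total drift of $p_i$ is $O(N_*^{(\gamma-1)/2})$, so all the $p_i$ stay in one compact subset of $(p_c,1)$. Lemma 2.6 applies to the last vector, and $\sum_iN_i^\gamma\le Cn^\gamma$. $\Box$

### 5.2 Coarse graining

Fix a small $\varepsilon>0$, and put $r=\lceil\log^4n\rceil$. The *cells* are the boxes $ri+\{0,\dots,r-1\}^d$, $i\in\mathbb Z^d$. The distance between cells is the $\ell^\infty$ distance between their indices. Each edge is assigned to the cell of its lower endpoint.

**Definition 5.1.** A vertex $v$ is *deep* if an open path joins it to the boundary of $v+[-r,r]^d$. A cell $Q$ is *good* if the following hold, and *bad* otherwise.

- **(G1)** Each cell within distance $1$ of $Q$ contains a deep vertex. All deep vertices of these cells are joined by open paths lying in the cells within distance $2$ of $Q$.
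- **(G2)** The number of deep vertices in $Q$ is $(1\pm\varepsilon)\theta r^d$, and the sum of their open degrees is $(1\pm\varepsilon)2\rho r^d$.

A cell is bad with probability at most $e^{-c\sqrt r}$. Indeed, by (S3), replacing $r$ by $\lceil\sqrt r\rceil$ in the definition of depth alters nothing near $Q$, except with such a probability. The sums in (G2) then have dependence range $O(\sqrt r)$, and Hoeffding's inequality applies on sublattices. The connections in (G1) come from (S2).

**Definition 5.2.** A cell $Q$ is *suspect* if, for some collection of cells within distance $2$ of $Q$, the conditional probability that $Q$ is bad, given the edges assigned to that collection, exceeds $n^{-2d}$.

Bad cells are suspect. By Markov's inequality, a cell is suspect with probability at most $e^{-c\log^2n}$. These events have finite dependence range.

Let $\Lambda$ be the set of cells with indices in $[-n,n]^d$. Let $F$ consist of the suspect cells in $\Lambda$ and the cell of the origin. A union bound gives a constant $C_\varepsilon$ such that, with $J=C_\varepsilon n^\gamma/\log^2n$,
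$$\mathbb P_p(|F|>J)\le e^{-(D+2)n^\gamma}.\tag{5.3}$$
The number of subsets of $\Lambda$ of size at most $J$ is $e^{o(n^\gamma)}$.

Suppose that $\mathcal C$ lies in the cells of $\Lambda$ and has more than $(2r+1)^d$ vertices, so that all its vertices are deep. By (G1), it contains exactly the deep vertices of each good cell that it meets. Suppose also that $F_0$ contains all bad cells of $\Lambda$, that $|F_0|\le J$, and that $\mathcal C$ meets $g$ cells outside $F_0$. Then
$$|V(\mathcal C)|=(1\pm\varepsilon)\theta r^dg+o(n),\qquad n(\mathcal C)=(1\pm\varepsilon)\rho r^dg+o(n).\tag{5.4}$$

### 5.3 Proof of the first part

**The upper bound.** If $n(\mathcal C)=n$ and $|F|\le J$, then (5.4) gives $|V(\mathcal C)|\ge(1-3\varepsilon)\theta n/\rho$. Use (S1) and (5.3), and let $\varepsilon\to0$. We obtain
$$\mathbb P_p(n(\mathcal C)=n)\le e^{-(D-o(1))n^\gamma}.$$
Summation gives the same bound for $\mathbb P_p(n\le n(\mathcal C)<\infty)$. It remains to prove the matching lower bound on $a_n(\beta)$.

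**Freezing a few edges.** Put $k=(1-10\varepsilon)\theta n/\rho$. By (S1), (5.3) and the pigeonhole principle, there is a deterministic set $F_0$, with $|F_0|\le J$, such that
$$\mathcal E=\{k\le|V(\mathcal C)|\le(1+\varepsilon)k,\ F=F_0\}$$
has probability at least $e^{-(D+o(1))n^\gamma}$.

Let $S$ be the set of edges assigned to cells within distance $3$ of $F_0$. Fix $\omega\in\mathcal E$, and obtain $\omega'$ by resampling all edges outside $S$. No cell of $\Lambda\setminus F_0$ is suspect in $\omega$. Hence, with probability $1-O(n^{-d})$, all these cells are good in $\omega'$.

We claim that, in this case, the clusters $\mathcal C$ and $\mathcal C'$ of the origin in $\omega$ and $\omega'$ meet the same cells. Follow an $\omega$-open path from $0$, and let $v$ be its current vertex. The following statements hold inductively.

- If the cell of $v$ is in $F_0$, then $v\in\mathcal C'$.
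- Otherwise, $\mathcal C'$ contains all $\omega'$-deep vertices in the cells within distance $1$ of the cell of $v$.

They hold at $0$, whose cell is in $F_0$. A step from a cell of $F_0$ uses an edge of $S$. It ends at a vertex whose depth is determined by $S$, and which is therefore $\omega'$-deep. If the new cell is outside $F_0$, we apply (G1).

A step from a cell outside $F_0$ into a cell of $F_0$ ends at an $\omega'$-deep vertex for the same reason, and this vertex is in $\mathcal C'$ by induction. For a step between cells outside $F_0$, the new cell contains an $\omega'$-deep vertex. That vertex is in $\mathcal C'$ by induction, and we again apply (G1).

So $\mathcal C'$ meets every cell that $\mathcal C$ meets. In particular it is large, and all its vertices are deep. Now exchange $\omega$ and $\omega'$. An $\omega'$-open path from $0$, while it stays in $\Lambda$, visits only cells met by $\mathcal C$. Since $\mathcal C$ is far from the boundary of $\Lambda$, the claim follows.

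By (5.4), applied to both configurations,
$$(1-13\varepsilon)n\le n(\mathcal C')\le(1-6\varepsilon)n.\tag{5.5}$$
In the exploration of $\mathcal C'$, the edges tested outside $S$ are independent Bernoulli variables. Thus, with high probability,
$$|n(\mathcal C')-pT(\mathcal C')|\le|S|+\sqrt n\log n\le n^\gamma(\log n)^C.\tag{5.6}$$

Sum over the restrictions to $S$ of the configurations in $\mathcal E$. We find a pair $\mathbf v=(n',m')$, with $n'$ in the range (5.5) and $|m'-\beta n'|\le n^\gamma(\log n)^C$, such that
$$\sigma'_{\mathbf v}\,p^{n'}(1-p)^{m'}\ge e^{-(D+o(1))n^\gamma}.$$

**Correcting the size and perimeter.** Put $\mathbf v'=(n'',m'')=(n,\lfloor\beta n\rfloor)-\mathbf v-\mathbf e$. Then $5\varepsilon n\le n''\le13\varepsilon n$, and $|m''-\beta n''|\le n^\gamma(\log n)^C$. Lemma 5.1 and (5.2) give
$$\sigma'_{\mathbf v'}\,p^{n''}(1-p)^{m''}\ge\exp\big(-C(\varepsilon n)^\gamma-\varepsilon^{-1}n^{2\gamma-1}(\log n)^C\big),$$
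where the first constant does not depend on $\varepsilon$. Since $2\gamma-1<\gamma$, Lemma 2.5 yields
$$a_n(\beta)\ge e^{-(D+C\varepsilon^\gamma+o(1))n^\gamma}.$$
Let $\varepsilon\to0$. $\Box$

### 5.4 Proof of the second part

Each of the two laws is obtained by conditioning $\mathbb P_p$ on an event of probability at least $e^{-(D+1)n^\gamma}$. By (5.3), we may assume that $|F|\le J$.

Let $\mathcal S$ be the set of cells that meet $\mathcal C$ and are at distance more than $10$ from $F$. Then $|\mathcal S|\ge cn/r^d$. By (G1), every neighbour of a cell of $\mathcal S$ meets $\mathcal C$. So $\mathcal S$ has at most $CJ$ boundary edges in the lattice of cells.

By the isoperimetric inequality, the components $\mathcal S_i$ of $\mathcal S$ satisfy $\sum_i|\mathcal S_i|^\gamma\le Cn^\gamma$. Hence one of them has at least $cn/r^{d^2}$ cells. Let $U$ be the set of vertices of $\mathcal C$ in these cells.

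Fix any vertex $v$. Consider two cells of this component at distance at least $3$ from the cell of $v$. They are joined by a path of good cells that stays at distance at least $3$: where necessary, make a detour along the cells at distance exactly $3$, which are good by the definition of $\mathcal S$. By (G1), all but $(5r)^d$ vertices of $U$ therefore lie in one component of $\mathcal C-v$.

Take a centroid, with respect to $U$, of the tree of blocks and vertices of $\mathcal C$. By the previous paragraph it is not a vertex, so it is a block $B$. The branch at each vertex of $B$ carries at most half of $U$, and therefore at most $(5r)^d$ vertices of $U$. Hence
$$|V(B)|\ge|U|/(5r)^d\ge n/(\log n)^C.\qquad\Box$$

## 6 Appendix: Proof of Theorem 2.4

### 6.1 Outline

Lemma 3.2 gives heavy classes of animals but does not control their ratio. We find two such classes, with ratios essentially on either side of $\beta$. We then cut a member of each into $O(\log n)$ pieces, and reassemble some of the pieces to reach the required size and perimeter.

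### 6.2 Choosing the weights

Let $\psi(t)=\log\lambda(e^t)$ and $H(t)=\psi(t)-\beta t$. Straight paths show that $\psi(t)\ge2(d-1)t$, so $H(t)\to\infty$ as $t\to\infty$. For $t<0$, (2.2) gives
$$H(t)\le-\log(1-e^t)-\beta t,$$
with equality when $e^t\le1-p_c$. The right side decreases strictly until $e^t=\beta/(1+\beta)$, a value greater than $1-p_c$. So $H$ attains its minimum at some $t_*$ with $y=e^{t_*}>1-p_c$.

By (2.1), $\sigma_{n,\lfloor\beta n\rfloor}\le Cne^{nH(t_*)}$. We will show that
$$\sigma_{n,\lfloor\beta n\rfloor}\ge e^{nH(t_*)-C\log^2n}.\tag{6.1}$$
These bounds give $f(\beta)=e^{H(t_*)}=\lambda(y)y^{-\beta}$, and hence the theorem.

Write $w_t$ for the weight with parameter $e^t$. Take a small fixed interval centred at $t_*$, and a grid in it of mesh at most $1/n$ that includes the endpoints. For each grid point $t$, Lemma 3.2 with $N=4dn$ gives $(n_t,m_t)$ such that
$$n\le n_t\le16dn,\qquad w_t(\Gamma_{n_t,m_t})\ge n^{-C}.$$
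Put $\Delta_t=m_t-\beta n_t$. Since $w_{t_*}(\Gamma_{n_t,m_t})\le Cn$,
$$(t-t_*)\Delta_t\ge n_t\big(H(t)-H(t_*)\big)-C\log n\ge-C\log n .$$

Thus $\Delta_t\le C_2\log n$ at the left endpoint, and $\Delta_t\ge-C_2\log n$ at the right endpoint. There are consequently equal or neighbouring grid points $t,t'$ with
$$\Delta_t\le C_2\log n,\qquad\Delta_{t'}\ge-C_2\log n .$$

On animals with at most $16dn$ edges, the weights $w_t$ and $w_{t'}$ agree up to a bounded factor. By Lemma 3.1, there are sets $\mathcal A\subset\Gamma_{n_t,m_t}$ and $\mathcal A'\subset\Gamma_{n_{t'},m_{t'}}$, each of $w_t$-weight at least $n^{-C}$, on which $\kappa\le C\log n$.

### 6.3 Cutting into pieces

Let $A\in\mathcal A$, and choose a spanning tree. A tree with at least two vertices and degrees at most $2d$ has an edge leaving a fraction at least $1/(4d)$ of the vertices on each side. Cutting repeatedly gives a binary hierarchy of subtrees, of depth $O(\log n)$. Order the vertices so that each of these subtrees is an interval.

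A cyclic interval and its complement are then each a union of $O(\log n)$ subtrees. We call the subgraphs of $A$ induced by these subtrees *pieces*. A lattice edge between two pieces crosses the split defined by one of the $O(\log n)$ tree edges between pieces. There are therefore $O(\log^2n)$ such lattice edges.

Share each edge of $A$, and each outlying edge, equally among its endpoints in $V(A)$. Arrange the vertices in order around a circle of length $n_t$, giving each an arc whose length is its share of edges. Spread uniformly over this arc a charge equal to its share of outlying edges minus $\beta$ times its share of edges. The total charge is $\Delta_t$. Treat $A'\in\mathcal A'$ in the same way.

Let $n_0=n-C_3\log^2n$, with $C_3$ to be chosen. By averaging, the first circle has an arc of length $n_0$ and charge at most $C_2\log n$. The second has one of length $n_0$ and charge at least $-C_2\log n$.

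Take initial parts of these arcs, of lengths $u$ and $n_0-u$. By continuity, for some $u$ their combined charge is at most $C_2\log n$ in absolute value. Round to whole vertices, retain the pieces in these two intervals, and discard the rest. The vectors $(n(\cdot),m(\cdot))$ of the retained pieces sum to
$$(n_0,\beta n_0)+O(\log^2n).\tag{6.2}$$
The implied constant does not depend on $C_3$.

### 6.4 Reassembling the pieces

Given the lists of retained and discarded pieces up to translation, there are $e^{O(\log^2n)}$ possible pairs $(A,A')$. Indeed, it suffices to specify the owner and position of each piece, and the states of the edges between pieces. Moreover, $w_t(A)w_t(A')$ is at most $e^{O(\log^2n)}$ times the product of the weights of the pieces.

By (2.1), the possible discarded lists have total weight at most $n^{O(\log n)}$. The retained lists therefore have total weight at least $e^{-O(\log^2n)}$.

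By the pigeonhole principle, there are $l=O(\log n)$ vectors $\mathbf v_1,\dots,\mathbf v_l$, with sum as in (6.2), such that
$$\prod_{i=1}^l\sigma'_{\mathbf v_i}\ge e^{n_0H(t)-O(\log^2n)}\ge e^{nH(t_*)-O(\log^2n)} .$$

The remaining vector
$$(n,\lfloor\beta n\rfloor)-\sum_i\mathbf v_i-l\mathbf e$$
equals $C_3(\log^2n)(1,\beta)+O(\log^2n)$. For large $C_3$, Lemma 2.6 shows that some animal realises it. Concatenating all $l+1$ animals by Lemma 2.5 proves (6.1). $\Box$
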